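\documentclass[10pt]{article}
\usepackage[hmargin=25mm,vmargin=25mm]{geometry}
\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
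\newcommand{\Tate}{\mathrm{Tate}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Std}{\mathrm{Std}}
\newcommand{\cat}{\mathbf}
\newcommand{\mf}{\mathfrak}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\wh}{\widehat}

\title{Periodic cyclic sheaves and the passage from the categorical\\ to the classical local Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

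\begin{abstract}
We prove that the categorical local Langlands conjecture, with its expected compatibility with parabolic induction, implies a classical local Langlands correspondence for every quasi-split group $G$ over a $p$-adic field. The passage between them is the Tate construction for loop rotation. Assuming only the Fargues--Scholze conjecture for $G$, we show that the Tate construction kills every stratum of $\Bun_G$ except those of the pure inner forms. This identifies the 2-periodic derived category of their representations at a fixed infinitesimal parameter with 2-periodic $\DD$-modules on the Vogan stack. We also construct a circle action which does this for a whole component of parameters at once. Assuming compatibility with parabolic induction, we deduce a canonical bijection between irreducible representations and enhanced Langlands parameters, the expected description of generic and tempered representations, the $p$-adic Kazhdan--Lusztig multiplicity formula, and the $p$-adic analogue of Soergel's conjecture.
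\end{abstract}

\tableofcontents

\section{Introduction}

Loop rotation turns coherent invariants of a stack into topological ones. For a reductive group $H$ acting on a smooth quasi-projective variety $X$, Chen \cite{Ch:EL} proved that the completion of $HP(\Perf(X/H))$ at a semisimple element $z$ is the completed 2-periodic de Rham cohomology of $X^z/H^z$. One categorical level higher, the results of \cite{BZN:LC, Pr:IL, Ch:KD, BCHN:CC} give an equivalence
$$\Ind\big(\Coh(\LL^u \V)^{\Tate}\big) \simeq \DD(\V) \otimes_k k[u, u^{-1}]$$
for a smooth quotient stack $\V$. Here $\LL^u\V$ is the unipotent loop space and $u$ has degree two.

The main intended application of these results \cite{BZN:LR, BCHN:CC} is to the local Langlands correspondence. Let $G$ be a quasi-split connected reductive group over a $p$-adic field $F$. A semisimple parameter $\lambda: W_F \to {}^LG$ determines the \emph{Vogan stack}
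$$\V_\lambda = V_\lambda/H_\lambda, \qquad V_\lambda = \{N \in \Lie \wh G \mid \Ad(\lambda(w))N = |w| N \text{ for all } w\}, \qquad H_\lambda = Z_{\wh G}(\lambda).$$
It has finitely many points. Let $\Xi_\lambda$ be the set of \emph{enhanced parameters}, i.e. conjugacy classes of pairs $\xi = (N, \rho)$ with $N \in V_\lambda$ and $\rho \in \Irr \pi_0 Z_{H_\lambda}(N)$. It indexes the simple $\DD$-modules $\IC_\xi$ on $\V_\lambda$. The classical conjecture, in the form due to Vogan \cite{Vo}, says that $\Xi_\lambda$ also indexes the irreducible representations of the pure inner forms of $G$ with infinitesimal parameter $\lambda$, and that the stalks of the $\IC_\xi$ give the multiplicities in standard modules. The categorical conjecture of Fargues and Scholze \cite{FS} instead predicts an equivalence
$$D(\Bun_G) \simeq \IndCoh(\Par_G)$$
with ind-coherent sheaves on the stack of Langlands parameters.

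It has not been known how to deduce the first conjecture from the second. The category $D(\Bun_G)$ is glued from the representations of infinitely many groups $G_b(F)$, $b \in B(G)$, and the coherent complex attached to an irreducible representation has no evident relation to an enhanced parameter (see Section 1.2.1 of \cite{BMK}). Ben-Zvi, Chen, Helm and Nadler proposed in Section 1.4 of \cite{BCHN:CC} that the missing step is a Tate construction, which should cut all the groups $G_b$ down to the pure inner forms. Our goal is to prove this and to derive the classical correspondence from it.

We use two hypotheses, stated precisely in Definition \ref{Hyp}. Hypothesis (FS) is the Fargues--Scholze conjecture for $G$ with $\overline{\Q}_\ell$-coefficients. Hypothesis (Eis) adds the same conjecture for Levi subgroups, together with the expected compatibility with parabolic induction. Let
$$\Rep_\lambda = \bigoplus_{b \in H^1(F, G)} \Rep_\lambda(G_b)$$
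be the category of finite length representations of the pure inner forms whose constituents all have Fargues--Scholze parameter $\lambda$. We write $(-)^{\per}$ for base change to $k[u,u^{-1}]$. The following combines Theorem \ref{MainThm}, Corollary \ref{Numerical} and Proposition \ref{Cuspidal}.

\begin{theorem}[Localization to pure inner forms]\label{IntroLoc}
Assume \textup{(FS)}. For every $\lambda$, the Tate construction over $\lambda$ kills each stratum of $\Bun_G$ with nonzero Newton point, and it induces a canonical equivalence
$$\Phi_\lambda: \Ind\big(D^b(\Rep_\lambda)\big)^{\per} \xrightarrow{\ \simeq\ } \DD(\V_\lambda)^{\per}.$$
The category $\Rep_\lambda$ has exactly $|\Xi_\lambda|$ irreducible objects. Its supercuspidal ones inject canonically into the discrete enhanced parameters.
\end{theorem}

This theorem assumes nothing about Eisenstein series, about any other group, or about a classical correspondence. With parabolic induction we can match the two sets exactly. The following combines Theorems \ref{Bijection} and \ref{Standard} and Proposition \ref{Generic}.

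\begin{theorem}[Categorical implies classical]\label{IntroLLC}
Assume \textup{(Eis)}. For every $\lambda$ there is a unique bijection $\xi \mapsto \pi(\xi)$ from $\Xi_\lambda$ to $\Irr \Rep_\lambda$ such that $\Phi_\lambda$ takes the projective cover of $\pi(\xi)$ to a shift of $\IC_\xi$. It has the following properties.
\begin{enumerate}[\upshape(a)]
\item $\Rep_\lambda$ is equivalent to the category of finite-dimensional right modules over $\Ext^\bullet(\bigoplus \IC_\xi, \bigoplus \IC_\xi)$ on which all elements of large degree act by zero.
\item $\pi(\xi)$ is supercuspidal if and only if $\IC_\xi$ does not occur in the induction of a simple object from a proper Levi subgroup.
\item $\pi(N, \rho)$ is generic for the fixed Whittaker datum if and only if $N$ lies in the open orbit and $\rho$ is trivial.
\item $\pi(N,\rho)$ is tempered if and only if the parameter $(\lambda, N)$ is bounded.
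\item If $\Std(N, \rho)$ is the standard module with Langlands quotient $\pi(N,\rho)$, then
$$[\Std(N,\rho) : \pi(\xi)] = \sum_i \dim \Hom_{\pi_0 Z_{H_\lambda}(N)}\big(\rho, \mathcal{H}^i(\IC_\xi)_N\big).$$
\end{enumerate}
\end{theorem}

Part (a) is the $p$-adic analogue of Soergel's conjecture \cite{So}, and part (e) is the Kazhdan--Lusztig hypothesis of \cite{Vo}.

The circle action in Theorem \ref{IntroLoc} is defined only on a formal neighborhood of $\lambda$. Circle actions that are global in $\lambda$ are constructed in \cite{BCHN:CC} for unipotent parameters, and a general construction is left open there. We give one. Let $\mf X$ be a connected component of $\Par_G$, whose points are Weil--Deligne parameters $(r, N)$, and let $\G_m$ scale $N$ with weight $n$. For sufficiently divisible $n$, the pair $(r(\Fr^{n^2}), q^n)$ is a natural automorphism of every point of $\mf X/\G_m$, so it defines an $S^1$-action. The following combines Proposition \ref{Fibers} and Theorem \ref{Global}.

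\begin{theorem}[Periodic cyclic sheaves on a component]\label{IntroGlobal}
For sufficiently divisible $n$ and every $\lambda$ in $\mf X$, the part of $\Coh(\mf X/\G_m)^{\Tate}$ supported over $\lambda$ has ind-completion $\DD(\V_\lambda)^{\per}$. If \textup{(FS)} holds, then
$$\Coh(\mf X/\G_m)^{\Tate} \simeq \bigoplus_{b \in H^1(F,G)} D^b\big(\Rep_{\mf X}(G_b)\big)^{\per},$$
where $\Rep_{\mf X}(G_b)$ is the category of finitely generated representations in the Bernstein blocks lying over $\mf X$.
\end{theorem}

The main difficulty is that loop rotation is defined on the spectral side while the strata are defined on the automorphic side. We connect them by computing the determinant of Frobenius on the cohomology of local shtuka spaces in two ways. The spectral computation gives a power of the loop rotation automorphism. The automorphic computation gives a power of the Newton point $\nu_b$, by the following unconditional congruence (Theorem \ref{Congruence}).

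\begin{theorem}[Frobenius and the Newton point]
On the integral cohomology complex of a local shtuka space attached to $(G, b, \mu)$ at pro-$p$ level, the endomorphisms $\Fr^n$ and $(n\nu_b)(\varpi)^{\pm 1}$ are congruent modulo $\ell$ for all sufficiently divisible $n$.
\end{theorem}

Let us describe the related literature. The use of the Tate construction and the description of $\Par_G$ near $\lambda$ as a unipotent loop space come from \cite{BCHN:CC}, which treats affine Hecke algebras and $GL_n$, building on \cite{BCHN:CS}. The closest later work is that of Bertoloni Meli and Koshikawa \cite{BMK}. They construct semiorthogonal decompositions of $\IndCoh(\Par_G)$, classify its cuspidal objects, and relate their Eisenstein series to Lusztig's complexes through filtered $\DD$-modules. Their comparison with the strata of $\Bun_G$ assumes compatibility with Eisenstein series, and they announce a sequel on the relation to the classical correspondence. We do not use their decompositions. Statements like Theorem \ref{IntroLLC} are known for many groups by explicit comparison of Hecke algebras \cite{KL, Lu, Sol}, and our arguments for parts (d) and (e) are modeled on those in \cite{KL}. The congruence is modeled on the effectivity of the Weil descent datum in Theorem 3.49 of \cite{RZ}.

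We do not prove (FS) or (Eis); for progress on them see \cite{HM} and, in a different framework, \cite{Zh}. We also do not address endoscopic character identities, or the agreement of $\xi \mapsto \pi(\xi)$ with correspondences constructed by other means. It would be interesting to know whether Theorem \ref{IntroLLC} follows from (FS) alone.

We close the introduction with two small examples.

\begin{exmp}
Let $G = \G_m$, so that $B(G) = \Z$. A component of $\Par_G$ is $\Spec k[t^{\pm 1}] \times B\G_m$, and the stratum $b$ corresponds to sheaves of weight $\pm b$. Near $t = t_0$, loop rotation acts on these by $(t/t_0)^{\pm b}$. For $b \ne 0$ this function has no critical point and the Tate category vanishes. For $b = 0$ the action is trivial.
\end{exmp}

\begin{exmp}
Let $G = PGL_2$ and let $\lambda$ be the parameter of the trivial representation. Then $\V_\lambda = \mathbb{A}^1/\G_m$ with weight two, and $|\Xi_\lambda| = 3$. The three representations are the Steinberg and trivial representations of $G(F)$ and the trivial representation of the compact inner form. In Theorem \ref{IntroGlobal} one cannot take $n = 1$. In that case the stabilizer of the open orbit in $\mf X/\G_m$ is $\G_m$, the circle acts by an element of infinite order, and the nontrivial local system is lost.
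\end{exmp}

\subsection{Conventions and notation}

The field $F$ has uniformizer $\varpi$ and residue field $\mathbb{F}_q$. We fix a geometric Frobenius element $\Fr \in W_F$, so that $|\Fr| = q^{-1}$, and normalize $\deg: W_F \to \Z$ by $\deg \Fr = 1$. We take $k = \overline{\Q}_\ell$ with $\ell \neq p$, and fix an isomorphism $k \simeq \mathbb{C}$ and the corresponding positive $\sqrt q$. The $L$-group is formed with a finite Galois group, and parabolic induction is normalized.

Derived categories are $k$-linear stable $\infty$-categories, and $\Coh$ is the bounded coherent derived category. We write $\RHom$ for mapping complexes and $\Hom$, $\End$ for their $H^0$. For small $\cat C$, the category $\cat C^{\per}$ is idempotent completed. The image of an object $M$ in it is $M^{\per}$.

\section{Background}

This section collects the formal lemmas and the results from the literature that we need.

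\subsection{Circle actions on categories}

Let $S^1$ act on a stable category $\cat C$. The action determines an automorphism $\theta$ of the identity functor. The category $\cat C^{S^1}$ of equivariant objects is linear over $k[u] = C^\bullet(BS^1;k)$, and its mapping complexes are $\RHom(M,M')^{S^1}$. For small $\cat C$, we let $\cat C^{\Tate}$ be the idempotent completion of $\cat C^{S^1}[u^{-1}]$. An equivariant object vanishes there exactly when $u$ acts nilpotently on it. An $S^1$-action on a classical stack is the same as a natural automorphism of its points, and $\theta$ is the action of this automorphism on sheaves.

\begin{lemma}\label{Circle}
\leavevmode
\begin{enumerate}[\upshape(1)]
\item Every strictly full subcategory of $\cat C$ is invariant. A semiorthogonal decomposition of $\cat C$ induces one of $\cat C^{S^1}$ and one of $\cat C^{\Tate}$.
\item An object without negative self-extensions has at most one equivariant structure, and has one exactly when $\theta = 1$ on it. A $t$-structure on $\cat C$ induces one on $\cat C^{S^1}$, with heart $\{M \in \cat C^\heartsuit \mid \theta_M = 1\}$.
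\item Let $M \in \cat C^\heartsuit$. If $\theta_M - 1$ is surjective, then $u$ acts by zero on its kernel. If it is injective, then $u$ acts by zero on its cokernel.
\item If $\cat C = D^b(\cat A)$ and $\theta = 1$ on $\cat A$, then the forgetful functor has a canonical section $\cat C \to \cat C^{S^1}$. It induces $\cat C^{\per} \simeq \cat C^{\Tate}$ and commutes with $t$-exact equivariant functors.
\item Suppose that $\cat C$ has a bounded $t$-structure and that $\theta$ is unipotent on each object of the heart. Then pulling back the action along a finite cover $S^1 \to S^1$ does not change $\cat C^{S^1}$, up to rescaling $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because $S^1$ is connected and adjoints of equivariant functors are equivariant. In (2), the object has a discrete automorphism group, and $BS^1 = K(\Z,2)$, so the only obstruction is $\theta$ and there are no choices. The $t$-structure is invariant by (1).

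For (3), the right adjoint of the forgetful functor takes $M$ to an equivariant object $M'$ whose underlying object is the fiber of $\theta_M - 1$. Since $\RHom(-, M')^{S^1} = \RHom(-, M)$, the class $u$ acts by zero on $M'$. The left adjoint treats the cokernel in the same way.

For (4), part (2) identifies $\cat A$ with the heart of $\cat C^{S^1}$, and the section is the realization functor. It is natural because it is determined by its restriction to $\cat A$. The induced map $\RHom(M,M') \otimes k[u] \to \RHom(M,M')^{S^1}$ is an isomorphism modulo $u$. Its cone is bounded below and $u$ acts invertibly on it, so the cone vanishes. The heart generates $\cat C^{S^1}$, which proves (4).

For (5), a finite cover $S^1 \to S^1$ induces a map of classifying spaces with rationally acyclic fiber. So pullback is fully faithful on equivariant objects. It is surjective on hearts, because a unipotent automorphism of finite order is trivial.
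\end{proof}

\subsection{Periodic categories of finite length modules}\label{PeriodicSection}

We need to count simple objects after periodization. Let $\cat T$ be a small $k[u^{\pm 1}]$-linear stable category.

\begin{defn}
An object $M \in \Ind(\cat T)$ is \emph{finite} if $\RHom(K,M)$ has finite-dimensional $H^0$ and $H^1$ for all $K \in \cat T$. It then defines the function $\chi_M(K) = \dim H^0 - \dim H^1$ on $K_0(\cat T)$. The \emph{rank} of $\cat T$ is the dimension of the $\Q$-span of these functions.
\end{defn}

Rank is additive in semiorthogonal decompositions. Indeed, $K_0$ splits, a finite object restricts (as a functor) to each piece, and a finite functor on one piece extends to $\cat T$ by composing with the projection.

Let $A$ be an algebra of finite global dimension, finite over a central complete noetherian local $k$-algebra with residue field $k$. Let $\cat C_A$ be the bounded derived category of finite length $A$-modules. Then $\Ind(\cat C_A)$ is the category of torsion complexes, which derived completion identifies with the category of complete complexes \cite{DwG}. For a simple module $L$, the \emph{projective cover} $P_L \in \Ind(\cat C_A)$ is the object whose completion is the usual projective cover of $L$. The functor $\RHom(P_L, -)$ computes the multiplicity of $L$ in a finite length module, and
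$$\RHom(P_L^{\per}, P_{L'}^{\per}) = \Hom(P_L, P_{L'}) \otimes k[u^{\pm 1}].$$

\begin{lemma}\label{Rank}
The rank of $\cat C_A^{\per}$ is the number of simple $A$-modules. If $A$ is a power series ring and $M$ is a finite object with $\Ext^1(M,M) = 0$, then $M$ is a finite sum of shifts of $P_k^{\per}$.
\end{lemma}
\begin{proof}
View a finite object $M$ as a complete $A[u^{\pm 1}]$-module. Testing against the Koszul complex on generators of the central maximal ideal and applying Nakayama's lemma, we see that $H^0(M)$ and $H^1(M)$ are finitely generated. If they are projective, then $M$ is a sum of shifts of the $P_L^{\per}$. Otherwise, a map from such a sum which is surjective on cohomology has a fiber whose cohomology has smaller projective dimension. So $M$ is a finite extension of shifts of the $P_L^{\per}$, and the rank is at most the number of simple modules. The injective hulls give functions dual to the simple modules, so equality holds.

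If $A = k[[t_1, \ldots, t_m]]$, represent $M$ by a finite free $\Z/2$-graded module whose differential $d$ has entries in the maximal ideal. Each $\partial d/\partial t_i$ is a closed odd endomorphism, so it equals $[d, h_i]$ for some $h_i$. If $d \ne 0$, some $\partial d/\partial t_i$ vanishes at the origin to strictly lower order than $d$. This is impossible for $[d,h_i]$, so $d = 0$.
\end{proof}

\subsection{Loop spaces and $\DD$-modules}

Let $\V = V/H$ be the quotient of a smooth variety by an affine algebraic group. Its loop space is the derived stack $\LL\V = \{(v,h) \mid hv = v\}/H$, and we orient loop rotation so that $\theta$ acts by $h$. The unipotent loop space $\LL^u\V$ is the completion along the locus where $h$ is unipotent \cite{Ch:EL}. Thus $\Coh(\LL^u \V)$ consists of the coherent complexes supported on this locus, and $\theta$ is unipotent on each of them.

\begin{thm}[\cite{BZN:LC, Pr:IL, Ch:KD, BCHN:CC}]\label{Koszul}
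There is an equivalence $\Ind(\Coh(\LL^u\V)^{\Tate}) \simeq \DD(\V)^{\per}$ which matches the dualizing objects. It is compatible with $!$-pullback along smooth schematic maps and with pushforward along proper schematic maps.
\end{thm}

For the formal loop space, this is the Koszul duality of \cite{BZN:LC, Pr:IL}. Its functoriality is part of the main theorem of \cite{Ch:KD}, from which we forget the auxiliary grading. That formal and unipotent loops have the same Tate category is proved in \cite{BCHN:CC}; see also Section 1.2.1 of \cite{ES}.

Suppose now that $H$ has finitely many orbits on $V$, and let $\Xi$ index the simple objects $\IC_\xi$ of $\DD(\V)$.

\begin{lemma}\label{FiniteOrbits}
\leavevmode
\begin{enumerate}[\upshape(1)]
\item For bounded $M, M' \in \DD(\V)$ we have $\Hom(M^{\per}, M'^{\per}) = \prod_j \Ext^{2j}(M,M')$. The objects $\IC_\xi^{\per}$ have local endomorphism rings and are pairwise non-isomorphic, even up to shift.
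\item The category of compact objects of $\DD(\V)^{\per}$ has rank $|\Xi|$.
\item Suppose that a direct factor of $\DD(\V)^{\per}$ is equivalent to $\Ind(\cat C_A)^{\per}$ for a power series ring $A$. Then $P_k^{\per}$ corresponds to a shift of some $\IC_\xi^{\per}$, and $\IC_\xi$ is the extension by zero of a local system on an orbit.
\end{enumerate}
\end{lemma}
\begin{proof}
The $t$-structure on $\DD(\V)$ is left and right complete, so $\bigoplus_j M'[2j] = \prod_j M'[2j]$. This gives the formula in (1). The remaining claims of (1) follow, since simple objects have no negative extensions and no nonzero maps to one another.

The compact objects of $\DD(\V)$ have a semiorthogonal decomposition indexed by orbits. Its pieces are the compact objects of $\DD(BZ)$ for the stabilizers $Z$. The category $\DD(BZ)$ is that of local systems on the classifying space of $Z(\mathbb C)$. By \cite{GS}, it is the category of torsion dg modules over $H^\bullet(BZ^\circ) \rtimes \pi_0(Z)$. After periodization we may move this ring to degree zero and complete it. Its simple modules are then the irreducible representations of $\pi_0(Z)$, so (2) follows from Lemma \ref{Rank}.

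For (3), the costalks at points of $V$ are corepresented by compact generators. Hence the $\IC_\xi^{\per}$ are finite. Their functions $\chi$ are linearly independent, because the isotypic components of their costalks form a triangular matrix. By (1), each $\IC_\xi^{\per}$ lies either in the given factor or in its complement. The factor contains at least one of them since they generate, and at most one since it has rank one. Call it $\IC_\xi$, and let $j_!\rho$ be the extension by zero of its local system.

By (1), there are no extensions of any degree, in either direction, between $\IC_\xi$ and the other simple objects. Since $j_!\rho$ is indecomposable, it has no other constituent. The cone of $j_!\rho \to \IC_\xi$ is supported on the boundary of the orbit, so it vanishes. Therefore
\begin{equation}\label{CleanExt}
\Ext^\bullet(\IC_\xi, \IC_\xi) = \big(H^\bullet(BZ^\circ) \otimes \End_k \rho\big)^{\pi_0(Z)},
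\end{equation}
which is concentrated in even degrees. Since $\IC_\xi^{\per}$ is indecomposable, Lemma \ref{Rank} finishes the proof.
\end{proof}

\subsection{Langlands parameters as loops}

Let $Q$ be $\wh G$ or a Galois-stable parabolic or Levi subgroup containing the fixed maximal torus. Homomorphisms $r: W_F \to {}^LQ$ over the Galois group, with open kernel on inertia $I_F$, form a smooth stack. Over it, $\Par_Q$ is the derived zero locus of $\Ad r(\Fr) - q^{-1}$ in the vector bundle $(\Lie Q)^{r(I_F)}$. We write $\Par_G$ and $\Par_M$ when $Q = \wh G$ and $Q = \wh M$.

By Proposition VIII.2.5 of \cite{FS}, $\Par_G$ is the stack of Langlands parameters. Each connected component $\mf X$ is the quotient by $\wh G$ of a classical affine local complete intersection of finite type. The maximal ideals $\mf m_\lambda \subset \OO(\mf X)$ correspond to semisimple parameters. A representation $E$ of ${}^LG$ gives a vector bundle $\EE$ with an action of $W_F$, in which $\Fr$ acts by $r(\Fr)$. Every coherent sheaf on $\mf X$ is a quotient of some $\EE$, and $\Hom(\EE,-)$ is exact.

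Let $\lambda$ be a semisimple parameter for the Levi factor of $Q$, and define $\V_{Q,\lambda} = V_{Q, \lambda}/H_{Q,\lambda}$ as in the introduction with $Q$ in place of $\wh G$. The next lemma is known \cite{BCHN:CC, BMK}. We include a proof since we use the formula.

\begin{lemma}\label{LocalModel}
The map $\LL\V_{Q,\lambda} \to \Par_Q$ taking $(N,h)$ to $(r,N)$, where $r(w) = h^{\deg w}\lambda(w)$, identifies $\LL^u\V_{Q,\lambda}$ with the completion of $\Par_Q$ along the parameters whose Levi projection has semisimplification $\lambda$.
\end{lemma}
\begin{proof}
Put $J = Z_Q(\lambda(I_F))$, $s = \lambda(\Fr)$ and $H = H_{Q,\lambda} = J^s$. The homomorphisms $r$ whose restriction to inertia is conjugate to that of $\lambda$ form the open and closed substack $Js/J$. The map $H/H \to Js/J$, $h \mapsto hs$, is \'etale wherever $\Ad(hs) - 1$ is invertible on $\Lie J/\Lie H$, and in particular at unipotent $h$.

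By Jordan decomposition, this map identifies the groupoid of unipotent $h$ with the groupoid of those $r$ whose Frobenius semisimplification is conjugate to $\lambda$. These are the $r$ in the statement, because a reductive subgroup of ${}^LQ$ is conjugate into the Levi factor by the unipotent radical. So the map is an isomorphism on completions.

Finally, $V_{Q,\lambda}$ is the $q^{-1}$-eigenspace of $s$ on $\Lie J$. Near unipotent $h$, the operator $\Ad(hs) - q^{-1}$ is invertible on the other eigenspaces. The equation for $N$ therefore reduces to $hN = N$ on $V_{Q,\lambda}$.
\end{proof}

We write $\Coh_\lambda$ for complexes supported over $\lambda$. By the lemma, $\Coh_\lambda(\Par_G) = \Coh(\LL^u\V_\lambda)$ carries an action of $S^1$ by loop rotation. Since $H_\lambda$ has finitely many orbits on $V_\lambda$ \cite{Vo}, the equations $hN = N$ form a regular sequence, and $\LL\V_\lambda$ is classical.

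\subsection{The categorical conjecture}

We recall the following from Theorem I.5.1 and Section VII.7 of \cite{FS}. The category $D(\Bun_G) = D_{\mathrm{lis}}(\Bun_G,k)$ has stalk functors $i_b^*: D(\Bun_G) \to D(G_b(F))$ for $b \in B(G)$. Each has a fully faithful left adjoint $i_{b\sharp}$ and right adjoint $i_{b*}$, and there is a fully faithful extension by zero $i_{b!}$. An object is compact exactly when its stalks are compact and almost all zero. The functors $i_{b!}$ give a semiorthogonal decomposition of the compact objects.

The Newton point $\nu_b$ is a rational central cocharacter of $G_b$ defined over $F$. For sufficiently divisible $n$, we put
$$z_n = (n\nu_b)(\varpi) \in Z(G_b(F)).$$
We call $b$ \emph{pure} if $\nu_b = 0$. The pure elements form the subset $H^1(F,G) \subset B(G)$ \cite{Ko}. Their strata are open and their groups $G_b$ are the pure inner forms.

By Chapters IX and X of \cite{FS}, $\Perf(\Par_G)$ acts on $D(\Bun_G)$. The bundle $\EE$ acts, $W_F$-equivariantly, by the Hecke operator $T_E$, which preserves compact objects. The resulting action of $\OO(\Par_G)$ defines the Fargues--Scholze parameters. These are compatible with central characters and parabolic induction by Theorem I.9.6 of \cite{FS}.

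Fix a Whittaker datum $(U, \psi)$ and put $\WW = i_{1!}\cInd_{U(F)}^{G(F)}\psi$. Let $P \subset G$ be a standard parabolic subgroup with Levi factor $M$. The map $H^1(F,M) \to H^1(F,G)$ is injective. Each $b \in H^1(F,M)$ gives a parabolic subgroup $P_b \subset G_b$, and up to conjugacy every parabolic subgroup of a pure inner form arises in this way. We write $\mathrm{I}_P$ for induction from $P_b$. Let $Q \subset \wh G$ be the parabolic subgroup dual to $P$ or to its opposite. Which one is appropriate depends on normalizations, and we only require that the same choice be made throughout. There are maps
$$\Par_M \xleftarrow{\ \alpha\ } \Par_Q \xrightarrow{\ \beta\ } \Par_G.$$

\begin{defn}\label{Hyp}
We consider the following hypotheses.
\begin{itemize}
\item[(FS)] There is a $\Perf(\Par_G)$-linear equivalence $\bL_G: D(\Bun_G) \to \IndCoh(\Par_G)$ with $\bL_G(\WW) \simeq \OO$.
\item[(Eis)] (FS) holds for all standard Levi subgroups of $G$. For every standard parabolic subgroup $P$ and every $b \in H^1(F,M)$, there is an isomorphism of functors
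$$\bL_G \circ i_{b!} \circ \mathrm{I}_P \simeq \beta_*\alpha^! \circ \bL_M \circ i_{b!}.$$
The same holds with any standard Levi subgroup in place of $G$.
\end{itemize}
\end{defn}

Hypothesis (FS) is Conjecture I.10.2 of \cite{FS} with coefficients in $k$. Hypothesis (Eis) is the restriction to pure strata of the conjectured compatibility between geometric and spectral Eisenstein series; see \cite{He, HM} and Section 1.1 of \cite{BMK}. Under (FS), we identify the two categories by means of $\bL_G$.

We also recall the structure of a Bernstein block $\mf s$ of $G_b(F)$ \cite{Be, Re}. Represent $\mf s$ by a supercuspidal representation $\sigma$ of a Levi subgroup with central character of finite order. Let $\Omega$ be the torus of unramified characters of this Levi subgroup. The parabolic induction $\Pi$ of $\sigma \otimes \OO(\Omega)$ is a finitely generated projective generator of $\mf s$. Its invariants under any compact open subgroup form a finite projective $\OO(\Omega)$-module. The algebra $\End(\Pi)$ has finite global dimension and is finite over its center $\mf Z_{\mf s}$, which is the ring of invariants of a finite group acting on $\OO(\Omega)$.

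Each block lies over a single component $\mf X$. Under (FS), $\End(\Pi)$ is the endomorphism ring of a coherent complex on $\mf X$, so $\mf Z_{\mf s}$ is finite over $\OO(\mf X)$. For any $b$, let $\Rep_\lambda(G_b)$ consist of the finite length $\pi$ such that $\mf m_\lambda$ acts nilpotently on $i_{b!}\pi$. It is a direct sum of categories $\Rep_x$, indexed by the blocks $\mf s$ and the points $x \in \Spec \mf Z_{\mf s}$ above $\lambda$. Here $\Rep_x$ is the category of finite length modules over the completion of $\End(\Pi)$ at $x$, so Section \ref{PeriodicSection} applies to it. By the Artin--Rees lemma, $D^b(\Rep_\lambda(G_b))$ is the category of compact objects of $D(G_b(F))$ on which $\mf m_\lambda$ acts nilpotently. Thus $\Coh_\lambda(\Par_G)$ has a semiorthogonal decomposition with pieces $i_{b!}D^b(\Rep_\lambda(G_b))$.

\section{A localization theorem for periodic cyclic sheaves on the stack of parameters}

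\subsection{Frobenius and the Newton point}

This subsection uses neither hypothesis. Let $\mf o = \Z_\ell[\sqrt q]$. For a dominant cocharacter $\mu$, let $T_\mu$ be the Hecke operator with coefficients in $\mf o$ attached to the Weyl module. Its kernel is, up to a Tate twist, the perverse $!$-extension of the constant sheaf on the Schubert cell (Proposition VI.7.5 of \cite{FS}). It carries an action of the Weil group of any splitting field of $G$. For an open pro-$p$ subgroup $K \subset G(F)$, put
$$\mathcal{S} = i_b^*\, T_\mu\, i_{1!} \cInd_K^{G(F)} \mf o.$$
By Sections IX.2 and IX.3 of \cite{FS}, this is a compact object of $D(G_b(F), \mf o)$, and it computes the cohomology of a local shtuka space.

\begin{thm}\label{Congruence}
There is a sign $\epsilon$, depending only on conventions, such that $\Fr^n z_n^{\epsilon} \in 1 + \ell \End(\mathcal S)$ for all sufficiently divisible $n$.
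\end{thm}
\begin{proof}
We first work with coefficients in the finite ring $\Lambda = \mf o/\ell$. Then $D_{\mathrm{lis}}$ is the \'etale category, and $T_\mu$ is given by pullback to the Hecke stack, tensor product with the kernel, and proper pushforward (Section IX.2 of \cite{FS}). The Tate twist multiplies $\Fr^n$ by a unit of $\Lambda$, which has finite order, so we ignore it.

Choose a decent representative of $b$ (Section 4.3 of \cite{Ko}; Chapter 1 of \cite{RZ}). This means that for sufficiently divisible $s$, the element $b$ and the group $G_b(F)$ lie in $G(F_s)$, where $F_s/F$ is unramified of degree $s$ with Frobenius $\varsigma$, and
$$b\,\varsigma(b) \cdots \varsigma^{s-1}(b) = z_s.$$
Enlarging $s$, choose a finite Galois extension $F'/F$ which splits $G$ and has residue field $\kappa = \mathbb{F}_{q^s}$. The stacks $\Bun_G$ and $\Div^1_{F'}$, the Hecke stack and its Schubert cells are defined on perfectoid spaces over $\kappa$. By proper base change, we may compute the Hecke operator there.

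Let $\mathsf F$ be the absolute $q^s$-Frobenius. If $\mathcal Y$ is a $v$-stack over $\kappa$ with an isomorphism $\mathsf F_{\mathcal Y} \simeq \mathrm{id}$, then $\mathsf F_S$ is a natural automorphism of every object $S \to \mathcal Y$ of the $v$-site of $\mathcal Y$. It therefore induces a natural automorphism $\Theta$ of every complex of sheaves on $\mathcal Y$. This automorphism is trivial on constant sheaves. It commutes with tensor products and with pullback along maps that respect the chosen isomorphisms. By adjunction it also commutes with the left and right adjoints of these pullbacks.

The map $\mathsf F_S$ induces the identity on the Fargues--Fontaine curve of $S$. So all the stacks above have compatible isomorphisms $\mathsf F \simeq \mathrm{id}$. The kernel of $T_\mu$ is a truncation of the extension by zero of a constant sheaf. The object $i_{1!}\cInd_K^{G(F)} \Lambda$ is the $!$-pushforward of a constant sheaf along the \'etale map $\Spd \kappa/K \to \Bun_G$. Hence $\Theta = 1$ on both, and therefore on the complex
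$$\mathcal M = T_\mu\, i_{1!}\cInd_K^{G(F)} \Lambda \in D_{\text{\'et}}(\Bun_G \times \Div^1_{F'}, \Lambda).$$

Let $C$ be the completed algebraic closure of $F$. The bundle attached to $b$ gives a map $\Spd\kappa \to \Bun_G$, and $\mathcal S/\ell$ is the stalk of $\mathcal M$ at the point
$$\Spd C \to \Spd F' \to \Spd \kappa \times \Div^1_{F'} \to \Bun_G \times \Div^1_{F'}.$$
Since this point factors through $\Spd F'$, the Galois group of $F'$ acts smoothly on the cohomology of the stalk. Moreover $\mathsf F$ is an automorphism of $\Spd C$ over $\Spd\kappa \times \Div^1_{F'}$, so it acts on the stalk by an operator $\Theta_0$.

The operators $\Theta$ and $\Theta_0$ use two different identifications of the bundle with its pullback under $\mathsf F$. The first uses its Frobenius structure, and the second uses the fact that it is defined over $\kappa$. These differ by $b\,\varsigma(b)\cdots\varsigma^{s-1}(b)$. Since $\Theta = 1$, we obtain $\Theta_0 = z_s^{\pm 1}$.

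By Section IV.7 of \cite{FS}, an element of $W_{F'}$ acts on $\Spd C$ by its Galois action, composed with the power of $\mathsf F$ which makes it linear over $\overline{\mathbb F}_q$. So if $\Fr^n \in W_{F'}$, then for the appropriate sign $f = \Fr^n z_n^\epsilon$ acts on $H^\bullet(\mathcal S/\ell)$ through the Galois action. In particular, each $H^j(\mathcal S/\ell)$ is the union of the $G_b(F)$-subrepresentations $\ker(f^m - 1)$.

Since $\mathcal S$ is compact, composition with $f$ has finite orbits on each $\Ext^i(\mathcal S, H^j(\mathcal S/\ell))$. For $\Lambda$-modules this property is stable under subquotients and extensions, so it holds for $\Hom(\mathcal S, \mathcal S/\ell)$. This group contains $\End(\mathcal S)/\ell$. Hence $f^m \equiv 1$ modulo $\ell$ for some $m$, and we replace $n$ by any multiple of $mn$.
\end{proof}

\subsection{Loop rotation on a Bernstein block}

Assume (FS). Let $\mf s$ be a block of $G_b(F)$ lying over $\mf X$, and let $x \in \Spec \mf Z_{\mf s}$ lie above $\lambda$. By Lemma \ref{Circle}(1), loop rotation preserves $i_{b!}D^b(\Rep_x)$. So $\theta$ defines an element $\theta_x$ of the center of $\Rep_x$, which is the completion $\wh{\mf Z}_{\mf s, x}$. Since $\theta$ is unipotent, $\theta_x$ is congruent to $1$ modulo the maximal ideal. The central element $z_n$ defines a unit of $\mf Z_{\mf s}$.

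\begin{prop}\label{Rotation}
For sufficiently divisible $n$, we have $\theta_x^{\,n} = (z_n/z_n(x))^{-\epsilon}$.
\end{prop}
\begin{proof}
Let $\WW_{\mf X}$ be the summand of $\WW$ corresponding to $\OO_{\mf X}$. It is compact and supported on the trivial stratum. For a representation $E$ of ${}^LG$, put
$$\mathcal C_E = \RHom(i_b^* T_E \WW_{\mf X}, \Pi).$$
This is a perfect complex of $\OO(\Omega)$-modules with an action of $\Fr$. Its derived fiber at $t \in \Omega$ is $\RHom(i_b^*T_E\WW_{\mf X}, \Pi_t)$, where $\Pi_t$ is the parabolic induction of $\sigma \otimes t$.

\emph{Step 1: some $\mathcal C_E$ is nonzero at the generic point of $\Omega$.} Let $\eta \in \Spec\OO(\mf X)$ be the image of the generic point. The coherent complex $\mathcal A = i_{b\sharp}\Pi$ has endomorphism ring $\End(\Pi)$, so its localization at $\eta$ is nonzero. Since $\mf X$ is Gorenstein, the same holds for the dual of $\mathcal A$. Hence for some $E$ the complex
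$$\RHom(\mathcal A, \EE) = \RHom(\Pi, i_b^*T_E\WW_{\mf X})$$
is nonzero at $\eta$. It is a perfect $\End(\Pi)$-module with dual $\mathcal C_E$, so $\mathcal C_E$ is also nonzero at $\eta$. The localization of $\OO(\Omega)$ at $\eta$ is its fraction field $k(\Omega)$, because $\OO(\Omega)$ is a domain finite over $\OO(\mf X)$.

Fix $E$ and $j$ such that $H^j(\mathcal C_E) \otimes k(\Omega)$ has dimension $d > 0$, and let $\delta$ be the determinant of $\Fr^n$ on this space. Both $\delta$ and $\delta^{-1}$ are integral over $\OO(\Omega)$, so $\delta$ is a unit of $\OO(\Omega)$.

\emph{Step 2: $\delta z_n^{\epsilon d}$ is constant.} The object $\WW_{\mf X}$ lies in the thick subcategory generated by $i_{1!}\cInd_K^{G(F)} k$ for some $K$. Over a splitting field, $T_E$ is a finite sum of operators $T_\mu \otimes k$. So $i_b^*T_E\WW_{\mf X}$ is built by cones and summands, compatibly with $\Fr^n z_n^\epsilon$, from finitely many complexes $\mathcal S \otimes k$ as in Theorem \ref{Congruence}. Choose $n$ so that the congruence holds for all of them.

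For $t \in \Omega(\overline{\Z}_\ell)$, the representation $\Pi_t$ has an admissible lattice over a finite extension of $\mf o$ (Section II.4 of \cite{Vi}). The $\Ext$ groups from $\mathcal S$ to this lattice are finitely generated, so $\End(\mathcal S)$ acts on $\Ext^\bullet(\mathcal S \otimes k, \Pi_t)$ with integral eigenvalues. Therefore all eigenvalues of $\Fr^n z_n^\epsilon$ on the cohomology of the fiber of $\mathcal C_E$ at $t$ are congruent to $1$.

It follows that $(\delta z_n^{\epsilon d})(t) \equiv 1$ for all integral $t$ in the dense open set where the cohomology of $\mathcal C_E$ is locally free. This open set meets every fiber of $\Omega(\overline{\Z}_\ell) \to \Omega(\overline{\mathbb F}_\ell)$, since each fiber is Zariski dense. A unit on a torus is a constant times a character, and a nontrivial character is nonconstant on $\Omega(\overline{\mathbb F}_\ell)$. This proves the claim.

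\emph{Step 3: $\delta\,\theta_x^{-nd}$ is constant.} By Lemma \ref{LocalModel}, on the pullback of $\EE$ to $\LL\V_\lambda$ we have $\Fr^n = h^n\lambda(\Fr^n)$ and $\theta = h$. Let $c$ be the characteristic polynomial of $\lambda(\Fr^n)$ on $E$. By naturality of $\theta$,
\begin{equation}\label{Cayley}
c(\Fr^n\, \theta_{\FF}^{-n}) = 0 \quad \text{on} \quad \Ext^\bullet(\EE, \FF)
\end{equation}
for every $\FF \in \Coh_\lambda(\mf X)$. Since $\EE$ is compact, the same holds for every $\FF \in \Ind(\Coh_\lambda(\mf X))$.

Choose $t \in \Omega$ above $x$ and take $\FF = i_{b*}(\Pi/\mf m_t^a\Pi)$. A power of $\mf m_\lambda$ kills $\FF$, so it lies in $\Ind(\Coh_\lambda(\mf X))$. Naturality for the map $i_{b!} \to i_{b*}$ shows that $\theta_\FF$ is multiplication by $\theta_x$. Also $\RHom(\EE,\FF) = \mathcal C_E \otimes^L \OO(\Omega)/\mf m_t^a$. Taking the limit over $a$ in \eqref{Cayley}, we find that $c(\Fr^n\theta_x^{-n})$ kills the completion of $H^j(\mathcal C_E)$ at $t$. So over the fraction field of $\wh\OO_{\Omega,t}$, every eigenvalue of $\Fr^n$ is a constant multiple of $\theta_x^n$. This proves the claim.

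The ring $\wh{\mf Z}_{\mf s,x}$ injects into $\wh\OO_{\Omega,t}$, and by Steps 2 and 3 the element $(\theta_x^n z_n^\epsilon)^d$ is constant. The proposition follows, because the units congruent to $1$ form a torsion-free group.
\end{proof}

\subsection{Localization to pure inner forms}

We view $D^b(\Rep_\lambda)$ as a full subcategory of $\Coh_\lambda(\Par_G)$ by extension by zero. Its right orthogonal $\cat N_\lambda$ consists of the objects whose stalks at all pure $b$ vanish.

\begin{thm}\label{MainThm}
Assume \textup{(FS)}. Then $\cat N_\lambda^{\Tate} = 0$, and $\theta = 1$ on $\Rep_\lambda$. Hence there are canonical equivalences
$$D^b(\Rep_\lambda)^{\per} \simeq \Coh_\lambda(\Par_G)^{\Tate}, \qquad \Phi_\lambda: \Ind\big(D^b(\Rep_\lambda)\big)^{\per} \xrightarrow{\ \simeq\ } \DD(\V_\lambda)^{\per}.$$
\end{thm}
\begin{proof}
If $b$ is pure, then $z_n = 1$, so $\theta_x = 1$ by Proposition \ref{Rotation}. Lemma \ref{Circle}(4) then gives $D^b(\Rep_\lambda)^{\Tate} \simeq D^b(\Rep_\lambda)^{\per}$.

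Suppose $\nu_b \ne 0$. Some $F$-rational character of $G_b$ pairs nontrivially with $\nu_b$. Its valuation is a homomorphism $v: G_b(F) \to \Z$ with $v(z_n) \ne 0$. Let $\pi \in \Rep_x$ satisfy $\theta_\pi = 1$. By Proposition \ref{Rotation}, $z_n$ acts on $\pi$ by the scalar $z_n(x)$. Consider
$$\widetilde\pi = \pi \otimes_k k((y))/k[[y]], \qquad g \text{ acting by } \pi(g) \otimes \exp(v(g)y).$$
It is a union of iterated self-extensions of $\pi$, so it lies in the heart of $\Ind(D^b(\Rep_x))$. By Proposition \ref{Rotation}, $\theta$ acts on it by $\exp(-\epsilon\, v(z_n) y/n)$. Thus $\theta - 1$ is a unit times $y$, and it is surjective with kernel $\pi$. By Lemma \ref{Circle}(3), $u$ acts by zero on $\pi$.

By Lemma \ref{Circle}(2), such $\pi$ generate $D^b(\Rep_x)^{S^1}$, so $D^b(\Rep_x)^{\Tate} = 0$. By Lemma \ref{Circle}(1), every object of $\cat N_\lambda^{S^1}$ is a finite extension of objects of these categories. Hence $\cat N_\lambda^{\Tate} = 0$, and the first equivalence follows. The second is its composite with Lemma \ref{LocalModel} and Theorem \ref{Koszul}.
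\end{proof}

\begin{cor}\label{Numerical}
Assume \textup{(FS)}. Then $\Rep_\lambda$ has exactly $|\Xi_\lambda|$ irreducible objects.
\end{cor}
\begin{proof}
Compare the ranks of the compact objects on the two sides of $\Phi_\lambda$, using Lemmas \ref{Rank} and \ref{FiniteOrbits}(2).
\end{proof}

\subsection{Circle actions on connected components}

Fix a component $\mf X$. The restrictions $r|_{I_F}$ factor through a fixed finite quotient. So there is $n_0 > 0$ such that $r(\Fr^{n_0})$ lies in $\wh G$ and centralizes $r(W_F)$ for all $r$.

\begin{defn}
For a multiple $n$ of $n_0$, let $\G_m$ act on $\mf X$ by $t \cdot (r,N) = (r, t^nN)$, and put $\mf Y = \mf X/\G_m$. The element
$$\theta_n = (r(\Fr^{n^2}), q^n) \in \wh G \times \G_m$$
fixes $(r,N)$ and depends on it equivariantly. It therefore defines an $S^1$-action on $\mf Y$.
\end{defn}

Let $A_\lambda$ be the identity component of the kernel of $Z(H_\lambda) \to GL(V_\lambda)$. This torus acts trivially on the pairs $(N,h)$. So $\Coh_\lambda(\mf X)$ is the direct sum of categories $\Coh_\lambda(\mf X)_\chi$ indexed by the characters $\chi$ of $A_\lambda$.

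\begin{prop}\label{Fibers}
For sufficiently divisible $n$, the following hold for all $\lambda$ in $\mf X$.
\begin{enumerate}[\upshape(1)]
\item There is a central cocharacter $\gamma$ of $H_\lambda$ which has weight $n$ on $V_\lambda$ and satisfies $a := \lambda(\Fr^{n^2})\gamma(q^n) \in A_\lambda$.
\item $\Coh_\lambda(\mf Y)$ is a direct sum of copies of $\Coh_\lambda(\mf X)_\chi$ indexed by pairs $(\chi, j)$ with $j \in \Z$. Only the summand $(0,0)$ has a nonzero Tate category, and the circle acts on it by $n^2$-fold loop rotation.
\item For loop rotation, $\Coh_\lambda(\mf X)_\chi^{\Tate} = 0$ if $\chi \ne 0$. Consequently $\Ind(\Coh_\lambda(\mf Y)^{\Tate}) \simeq \DD(\V_\lambda)^{\per}$.
\end{enumerate}
\end{prop}
\begin{proof}
The element $\lambda(\Fr^{n_0})$ is central in $H_\lambda$ and acts on $V_\lambda$ by the scalar $q^{-n_0}$, which has infinite order. So there is a central cocharacter $\gamma_0$ which has some weight $m > 0$ on $V_\lambda$. (If $V_\lambda = 0$, take $\gamma_0$ trivial and $m=1$.) The element $a_0 = \lambda(\Fr^{mn_0})\gamma_0(q^{n_0})$ lies in the kernel of $Z(H_\lambda) \to GL(V_\lambda)$. Let $m'$ be the number of components of this kernel. If $mm'n_0$ divides $n$, then (1) holds with $\gamma = \gamma_0^{n/m}$, since $a = a_0^{n^2/(mn_0)}$.

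The integers $m$ and $m'$ can be chosen to depend only on the pair $(H_\lambda, V_\lambda)$. There are finitely many such pairs up to isomorphism. Indeed, the $H_\lambda$ are stabilizers of closed orbits in an affine scheme of finite type, so they form finitely many conjugacy classes by Luna's slice theorem, and $V_\lambda$ is a subrepresentation of $\Lie\wh G$. This proves (1).

The subgroup $\{(\gamma(t)^{-1},t)\} \subset H_\lambda \times \G_m$ acts trivially on the pairs $(N,h)$. So $\LL\V_\lambda/\G_m \simeq \LL\V_\lambda \times B\G_m$, which gives the decomposition in (2). On the summand $(\chi,j)$ we have
$$\theta_n = \chi(a)\, q^{nj}\, \theta^{n^2}.$$
The summand $(0,0)$ consists of sheaves on the quotient of $\{(N,h)\}$ by $H_\lambda/A_\lambda$, where $\theta_n$ and $h^{n^2}$ define the same circle action. If $\chi = 0$ and $j \ne 0$, then $\theta_n - 1$ is invertible and there are no nonzero equivariant objects.

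Suppose $\chi \ne 0$, and let $\FF$ be a sheaf in the summand $(\chi,j)$ with $\theta_n = 1$. Choose a cocharacter $\gamma'$ of $A_\lambda$ with $e = \langle\chi,\gamma'\rangle \ne 0$. Push $\OO_{\G_m} \boxtimes \FF$ forward along the affine map
$$\G_m \times \LL\V_\lambda \to \LL\V_\lambda, \qquad (t,N,h) \mapsto (N, \gamma'(t)h).$$
On the resulting quasicoherent sheaf, $\theta_n$ acts by $t^{en^2}$. So $\theta_n - 1$ is injective, and its cokernel has $\FF$ as a summand. By Lemma \ref{Circle}(3), $u$ acts by zero on $\FF$, which proves (2). The same argument with $\theta$ in place of $\theta_n$ proves the vanishing in (3). The last claim follows from Lemma \ref{Circle}(5) and Theorem \ref{Koszul}.
\end{proof}

\begin{thm}\label{Global}
Assume \textup{(FS)}, let $n$ be as in Proposition \ref{Fibers}, and put $\cat P = \bigoplus_{b \in H^1(F,G)} D^b(\Rep_{\mf X}(G_b))$. Then $\Coh(\mf Y)^{\Tate} \simeq \cat P^{\per}$.
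\end{thm}
\begin{proof}
Call an operator \emph{mixed} if it is killed by a nonzero polynomial whose roots lie in $q^{n\Z}$. Let $\cat M \subset \Coh(\mf X)$ consist of the $\FF$ such that $\Fr^{n^2}$ is mixed on $\Ext^\bullet(\EE,\FF)$ for every $E$. It is stable under truncation, and its heart is a Serre subcategory. Let $\Coh(\mf Y)_1$ consist of the objects on which $\theta_n$ is unipotent. By Lemma \ref{Circle}(2), it has the same equivariant objects as $\Coh(\mf Y)$.

\emph{Step 1: pullback is an equivalence $\Coh(\mf Y)_1 \to \cat M$.} A mapping complex on $\mf X$ is the sum of the mapping complexes on $\mf Y$ into all $\G_m$-twists. Twisting by $j$ multiplies $\theta_n$ by $q^{nj}$. So only $j = 0$ contributes, and the functor is fully faithful.

Scaling by $q^n$ is isomorphic to the identity of $\mf X$, so $\G_m$ acts trivially on $\OO(\mf X)$. Hence the finite $\OO(\mf X)$-module $\Ext^\bullet(\EE,\FF)$ has finitely many weights. Since $\theta_n = \Fr^{n^2}$ on $\EE$, the functor lands in $\cat M$.

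Conversely, let $\FF$ be a sheaf in $\cat M$. A surjection $\EE \to \FF$ factors through $\EE/c(\Fr^{n^2})\EE$ for a polynomial $c$ with roots in $q^{n\Z}$. Each generalized eigenspace of this quotient lies in $\Coh(\mf Y)_1$ after a twist. Applying the same argument to the kernel presents $\FF$ as the cokernel of a map between sheaves in the image. Since the functor is $t$-exact and fully faithful, it is essentially surjective.

\emph{Step 2: $\cat P \subset \cat M$.} Let $\Pi$ be the projective generator of a block of a pure $G_b$. The completion at $\lambda$ of the finite $\OO(\mf X)$-module $\Ext^\bullet(\EE, i_{b!}\Pi)$ is the limit of the groups $\Ext^\bullet(\EE, \FF_m)$, where $\FF_m = i_{b!}(\Pi/\mf m_\lambda^m\Pi)$. By Theorem \ref{MainThm}, $\theta = 1$ on $\FF_m$, and no nonzero summand of $\FF_m$ vanishes in the Tate category. So $\FF_m \in \Coh_\lambda(\mf X)_0$ by Proposition \ref{Fibers}(3).

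Thus only the $A_\lambda$-invariants of $E$ contribute to $\Ext^\bullet(\EE,\FF_m)$, and $\Fr^{n^2} = h^{n^2} a\,\gamma(q^{-n})$ acts there by $\gamma(q^{-n})$. This operator is killed by a polynomial with roots in $q^{n\Z}$ which is independent of $m$. So $\Fr^{n^2}$ is mixed on the completion at $\lambda$, and hence on a Zariski neighborhood of $\lambda$. By quasicompactness it is mixed on all of $\Ext^\bullet(\EE, i_{b!}\Pi)$.

\emph{Step 3.} The circle now acts on $\cat M$ and on $\cat P$. On the heart of $\cat P$, the automorphism $\theta_n$ is a unipotent element of each reduced ring $\mf Z_{\mf s}$, so it is trivial. Thus $\cat P^{\Tate} \simeq \cat P^{\per}$. By Lemma \ref{Circle}(1), it remains to show that $u$ is nilpotent on any $\FF \in \cat M^{S^1}$ whose pure stalks vanish.

The complex $\RHom(\FF,\FF)$ is bounded, because $\FF$ is built from finitely many objects $i_{b\sharp}\Pi$ and has bounded stalks. Its cohomology is therefore finite over $\OO(\mf X)$. By the graded Nakayama lemma, the cohomology of $\RHom(\FF,\FF)^{S^1}$ is finite over $\OO(\mf X)[u]$. So each cohomology group of $\mathcal R = \RHom(\FF,\FF)^{S^1}[u^{-1}]$ is finite over $\OO(\mf X)$.

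Let $\mathcal K$ be the Koszul complex on generators of $\mf m_\lambda$. Then $\FF \otimes \mathcal K$ is an equivariant object of $\Coh_\lambda(\mf Y)$ whose pullback lies in $\cat N_\lambda$. Its component $(0,0)$ vanishes in the Tate category by Theorem \ref{MainThm} and Lemma \ref{Circle}(5), and its other components vanish by Proposition \ref{Fibers}(2). Hence $\mathcal R \otimes \mathcal K = 0$ for every $\lambda$, and $\mathcal R = 0$ by Nakayama's lemma.
\end{proof}

\section{A local Langlands correspondence for pure inner forms}

For $\pi \in \Irr\Rep_\lambda$, let $P_\pi \in \Ind(D^b(\Rep_\lambda))$ be its projective cover in the sense of Section \ref{PeriodicSection}. We abbreviate $\Phi_\lambda(M^{\per})$ to $\Phi_\lambda(M)$.

\subsection{Supercuspidal representations}

\begin{prop}\label{Cuspidal}
Assume \textup{(FS)}, and let $\sigma \in \Irr\Rep_\lambda$ be supercuspidal. There is a unique $\xi = (N,\rho) \in \Xi_\lambda$ such that $\Phi_\lambda(P_\sigma)$ is a shift of $\IC_\xi^{\per}$. It determines $\sigma$, and the parameter $(\lambda,N)$ is discrete.
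\end{prop}
\begin{proof}
For a supercuspidal block, $\End(\Pi)$ is an Azumaya algebra over a smooth center. So the factor $\Rep_x$ containing $\sigma$ is the category of finite length modules over a power series ring $A$. The dimension of $A$ is the split rank of the center of $G$, which is $\dim Z(\wh G)^{W_F}$. Lemma \ref{FiniteOrbits} gives the existence and uniqueness of $\xi$, and $P_\sigma^{\per}$ determines $\sigma$.

The ring $A$ is the completion of the ring \eqref{CleanExt}, whose dimension is the rank of $Z = Z_{H_\lambda}(N)$. So the identity component of $Z(\wh G)^{W_F}$ is a maximal torus of $Z$. This says that $(\lambda,N)$ is discrete.
\end{proof}

\subsection{Parabolic induction and the bijection}

From now on we assume (Eis). Let $P$, $M$ and $Q$ be as before, and suppose that $\lambda$ is the image of a semisimple parameter $\lambda_M$ for $M$. We have maps of Vogan stacks
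$$\V_M = V_M/H_M \xleftarrow{\ \alpha\ } \V_Q = V_Q/H_Q \xrightarrow{\ \beta\ } \V_\lambda.$$
The map $\alpha$ is smooth. The map $\beta$ is proper and schematic, because $Q$ is defined by a cocharacter of $H_\lambda$. Lusztig's induction functor is $\ind_Q = \beta_*\alpha^!: \DD(\V_M) \to \DD(\V_\lambda)$. By the decomposition theorem, it takes each simple object to a finite sum of shifts of simple objects.

\begin{prop}\label{Induction}
On $\Ind(D^b(\Rep_{\lambda_M}))^{\per}$, we have $\Phi_\lambda \circ \mathrm I_P \simeq \ind_Q \circ\, \Phi_{\lambda_M}$.
\end{prop}
\begin{proof}
By Lemma \ref{LocalModel}, the spectral functor in (Eis) restricts to
$$(\LL\beta)_*(\LL\alpha)^!: \Coh(\LL^u\V_M) \to \Coh(\LL^u\V_\lambda).$$
Coherence is preserved because $\LL\alpha$ is quasi-smooth and $\LL\beta$ is proper. This functor is $S^1$-equivariant. By (Eis), it restricts to the $t$-exact functor $\mathrm I_P: D^b(\Rep_{\lambda_M}) \to D^b(\Rep_\lambda)$, so it commutes with the sections of Lemma \ref{Circle}(4).

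It remains to identify the induced functor on Tate categories with $\ind_Q$. Theorem \ref{Koszul} applies to $\beta$, but $\alpha$ need not be schematic. Consider $g: V_Q/H_M \to V_Q/H_Q$. Both $g$ and $\alpha g$ are smooth and schematic. So the functor induced by $(\LL\alpha)^!$ agrees with $\alpha^!$ after composing with $g^!$. Since $g$ is a fibration in affine spaces, $g^!$ is fully faithful, and the two functors agree.
\end{proof}

\begin{thm}\label{Bijection}
There is a unique bijection $\xi \mapsto \pi(\xi)$ from $\Xi_\lambda$ to $\Irr\Rep_\lambda$ such that $\Phi_\lambda(P_{\pi(\xi)})$ is a shift of $\IC_\xi^{\per}$. Parts \textup{(a)} and \textup{(b)} of Theorem \ref{IntroLLC} hold.
\end{thm}
\begin{proof}
By second adjointness, $\mathrm I_P$ preserves finitely generated projective representations. Since it is compatible with Fargues--Scholze parameters, it takes each $P_\sigma$ to a finite sum of objects $P_\pi$. If $\pi$ is a quotient of $\mathrm I_P\sigma$, then $P_\pi$ is one of these summands.

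Every $\pi \in \Irr\Rep_\lambda$ is a quotient of $\mathrm I_P\sigma$ for some $P$ and some supercuspidal $\sigma$. By Proposition \ref{Cuspidal} for $M$ and Proposition \ref{Induction}, $\Phi_\lambda(\mathrm I_PP_\sigma)$ is a finite sum of shifts of objects $\IC_\xi^{\per}$. These have local endomorphism rings. By the Krull--Schmidt theorem, the indecomposable summand $\Phi_\lambda(P_\pi)$ is a shift of $\IC_\xi^{\per}$ for a unique $\xi$. The map $\pi \mapsto \xi$ is injective, and it is bijective by Corollary \ref{Numerical}.

Choose shifts such that $\mathcal I = \bigoplus_\xi \IC_\xi[e_\xi]$ satisfies $\Phi_\lambda(\bigoplus P_\pi) \simeq \mathcal I^{\per}$. By Lemma \ref{FiniteOrbits}(1), the odd self-extensions of $\mathcal I$ vanish, and
$$\End\Big(\bigoplus_\pi P_\pi\Big) \simeq \prod_j \Ext^j(\mathcal I,\mathcal I).$$
The category $\Rep_\lambda$ is that of finite length right modules over the left side. Shifting the summands of $\mathcal I$ does not change the underlying ungraded $\Ext$ algebra, so (a) follows.

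Finally, $\pi$ fails to be supercuspidal exactly when $P_\pi$ is a summand of $\mathrm I_PP_\sigma$ for some proper $P$ and some irreducible $\sigma$. So (b) follows from Proposition \ref{Induction} and the bijections for Levi subgroups.
\end{proof}

\subsection{Generic, tempered and standard representations}

We call $\pi$ \emph{generic} if it is a quotient of the Whittaker representation $W = \cInd_{U(F)}^{G(F)}\psi$.

\begin{prop}\label{Generic}
Let $\xi_0$ be the open orbit with the trivial local system. Then $\pi(\xi_0)$ is the only generic irreducible object of $\Rep_\lambda$.
\end{prop}
\begin{proof}
Let $\Gamma_\lambda$ be the right adjoint to the inclusion of the objects supported over $\lambda$. The stack $\LL\V_\lambda$ has virtual dimension zero, and its presentation shows that its canonical bundle is trivial. So $\Gamma_\lambda\WW = \Gamma_\lambda\OO$ is the dualizing complex of $\LL^u\V_\lambda$.

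This object has two lifts to $\Ind(\Coh(\LL^u\V_\lambda)^{S^1})$. One is the natural lift of the dualizing complex, and the other is given by Lemma \ref{Circle}(4). Both are bounded below for the coherent $t$-structure, since $\Gamma_\lambda\OO$ is a colimit of uniformly bounded Koszul complexes. Bounded below objects of this category are the same as bounded below equivariant ind-coherent sheaves (Section 4 of \cite{Pr:IL}). The complex $\RHom(\Gamma_\lambda\OO,\Gamma_\lambda\OO)$ is the completion of $\OO(\mf X)$ at $\lambda$, placed in degree zero. So the two lifts agree by Lemma \ref{Circle}(2).

Therefore $\Phi_\lambda(\Gamma_\lambda W)$ is the dualizing object of $\DD(\V_\lambda)^{\per}$, which is a shift of $\IC_{\xi_0}^{\per}$. It follows that $\Ext^\bullet(W,\pi)$ has dimension one for $\pi = \pi(\xi_0)$ and vanishes for the other irreducible $\pi$. By exactness of the twisted Jacquet functor, these groups are concentrated in degree zero.
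\end{proof}

We recall the Langlands classification of parameters \cite{SZ}. Complete $N \in V_\lambda$ to an $\mf{sl}_2$-triple whose neutral element $x$ lies in $\Lie H_\lambda$. Then
$$\lambda(w) = \lambda_0(w)\,|w|^{y + x/2},$$
where $\lambda_0$ has bounded image, $y$ is semisimple with real eigenvalues, and $\lambda_0$, $y$ and the triple commute with one another. The parameter $(\lambda,N)$ is \emph{bounded} if $y = 0$.

After conjugation, the centralizer of $y$ is a standard Levi subgroup ${}^LM$, and $y$ is strictly negative on the unipotent radical of the corresponding $Q$. The reductive part of $Z_{H_\lambda}(N)$ centralizes $y$, so $\pi_0Z_{H_M}(N) = \pi_0Z_{H_\lambda}(N)$. Thus $(N,\rho)$ is also an enhanced parameter for $M$. Let $\pi_M(N,\rho)$ be the representation attached to it by Theorem \ref{Bijection}, and define
$$\Std(N,\rho) = \mathrm I_P\,\pi_M(N,\rho).$$

\begin{thm}\label{Standard}
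The representation $\Std(N,\rho)$ is a standard module with Langlands quotient $\pi(N,\rho)$. Parts \textup{(d)} and \textup{(e)} of Theorem \ref{IntroLLC} hold.
\end{thm}
\begin{proof}
\emph{Step 1: if $y$ is central, then $\pi(N,\rho)$ is essentially tempered.} In this step $P$ is an arbitrary standard parabolic subgroup. For an irreducible representation $\sigma$ of $M_b(F)$ with parameter $\lambda_\sigma$, define $y_\sigma$ by
$$|\omega(\lambda_\sigma(w))| = |w|^{\langle\omega,y_\sigma\rangle}$$
for all Galois-invariant characters $\omega$ of $\wh M$. By compatibility with central characters, $y_\sigma$ is the real exponent of the central character of $\sigma$, up to a universal sign. So this identification either matches the positive cones of $P$ and $Q$ for every $P$, or reverses them for every $P$.

Suppose that $\pi(N,\rho)$ is a quotient of $\mathrm I_P\sigma$, and conjugate so that $\lambda = \lambda_\sigma$. By Proposition \ref{Induction}, $\IC_{(N,\rho)}$ occurs in an object induced from $Q$. So we may assume that $N \in V_Q$. The element $y + x/2$ lies in $\Lie\wh M$, since it is determined by the hyperbolic part of $\lambda_\sigma(\Fr)$. Let $\omega$ be $Q$-dominant. The nilpotent element $N \in \Lie Q$ kills the $Q$-stable line in the representation of $\wh G$ of highest weight $\omega$. By $\mf{sl}_2$-theory,
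\begin{equation}\label{Casselman}
\langle\omega,\, y_\sigma - y\rangle = \omega(x)/2 \ge 0.
\end{equation}

We use the Steinberg representation to fix the sign. It is generic, so by Proposition \ref{Generic} its parameter is the bounded one with $N$ regular, and \eqref{Casselman} applies to it. It is a quotient of the representation induced from a Borel subgroup by the inverse square root of the modulus character. Hence the identification reverses the positive cones. (If $G$ is a torus there is no sign to determine.) By second adjointness, the inequalities \eqref{Casselman} are now exactly Casselman's criterion for essential temperedness \cite{Re}. The central exponent of $\pi(N,\rho)$ corresponds to $y$.

Return to a general $(N, \rho)$ and its associated $P$. By Step 1 for $M$, the representation $\pi_M(N,\rho)$ is essentially tempered. Its exponent is strictly positive for $P$, since $y$ is strictly negative for $Q$. So $\Std(N,\rho)$ is a standard module.

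\emph{Step 2: the multiplicity formula.} The spaces $\Lie H_\lambda$ and $V_\lambda$ are the eigenspaces of $y + x/2$ on $(\Lie\wh G)^{\lambda_0}$ with eigenvalues $0$ and $1$. On the part where $y$ has eigenvalue $c$, the map $\operatorname{ad}N: \Lie H_\lambda \to V_\lambda$ goes from $x$-weight $-2c$ to $x$-weight $2 - 2c$. It is therefore surjective for $c \le 0$.

The case $c = 0$ shows that $N$ lies in the open orbit of $V_M$. Let $H'$ and $V'$ be the kernels of $H_Q \to H_M$ and $V_Q \to V_M$. The case $c < 0$ shows that the $H'$-orbit of $N$ is open in $N + V'$. It is also closed, since $H'$ is unipotent. So the fiber $(N + V')/H'$ of $\alpha$ over $N$ is the classifying stack of a unipotent group.

Let $\Delta_N$ and $\Delta_N^M$ be the $*$-pushforwards of $k$ along the maps from a point to $\V_\lambda$ and $\V_M$ given by $N$. By base change and the previous paragraph, $\ind_Q\Delta_N^M$ is a shift of $\Delta_N$, equivariantly for $\pi_0Z_{H_M}(N)$. The complex $\RHom(\IC_\xi,\Delta_N)$ is dual to the stalk of $\IC_\xi$ at $N$. Let $\Delta_{N,\rho}$ and $\Delta^M_{N,\rho}$ be the summands which compute the multiplicity of $\rho$ in the stalks.

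Since $N$ lies in the open orbit of $V_M$, the only simple object with nonzero $\Ext$ groups to $\Delta^M_{N,\rho}$ is $\IC_{(N,\rho)}$, and these have total dimension one. So the periodic complex $Y = \Phi_{\lambda_M}^{-1}\big((\Delta^M_{N,\rho})^{\per}\big)$ has cohomology $\pi_M(N,\rho)$ in one parity and zero in the other. Since $\mathrm I_P$ is exact, $\mathrm I_PY$ has cohomology $\Std(N,\rho)$. By Proposition \ref{Induction}, $\Phi_\lambda(\mathrm I_PY)$ is a shift of $\Delta_{N,\rho}^{\per}$. Applying $\RHom(P_{\pi(\xi)}^{\per},-)$ gives
$$[\Std(N,\rho):\pi(\xi)] = \dim\Ext^\bullet(\IC_\xi,\Delta_{N,\rho}) = \sum_i \dim\Hom_{\pi_0Z_{H_\lambda}(N)}\big(\rho,\mathcal H^i(\IC_\xi)_N\big).$$

\emph{Step 3: the Langlands quotient.} Write the Langlands quotient of $\Std(\xi)$ as $\pi(\tau\xi)$. The map $\tau: \Xi_\lambda \to \Xi_\lambda$ is injective, by uniqueness in the Langlands classification \cite{Re} and Theorem \ref{Bijection} for Levi subgroups. By Step 2, either $\tau\xi = \xi$ or the orbit of $\tau\xi$ has strictly larger dimension than that of $\xi$. A permutation of a finite set with this property is the identity. This proves the first assertion and (e).

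Finally, a Langlands quotient is tempered exactly when $P = G$ and its central exponent vanishes. This is the condition $y = 0$, which proves (d).
\end{proof}

\end{document}
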